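\documentclass[leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathtools,enumerate}

\newcommand{\RR}{{\mathbb R}}
\newcommand{\TT}{{\mathbb T}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\PP}{{\mathbf P}}
\newcommand{\EE}{{\mathbf E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\oo}{\infty}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\mcl}{\mathcal}
\newcommand{\bx}{\mathbf x}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{question}{Question}
\numberwithin{equation}{section}

\begin{document}
\title[Critical noise and the affine curvature flow]{Hamilton-Jacobi equations with critical noise and the affine curvature flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{60H15, 35F21, 35B27, 35D40}
\keywords{Pathwise Hamilton-Jacobi equations, renormalization, affine curvature flow}

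\begin{abstract}
We consider one-dimensional Hamilton-Jacobi equations forced by a noise that is white in time and Brownian in space, the borderline regularity for the pathwise theory. The noise has size $\eps$ and is regularized at scale $\lambda$, by mollification or by viscosity. For every continuous Hamiltonian of polynomial growth, convex or not, we prove that the solutions converge when $\eps^{4/3}\log(1/\lambda)\to s$. The limit solves a deterministic equation, whose Hamiltonian is obtained by moving the graph of the original one by affine curvature for a time proportional to $s$. This identifies the small noise, small viscosity limit of scalar conservation laws forced by space-time white noise, and gives the sharp constant in an estimate of Leighton-Shor type.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the initial value problem
\begin{equation}\label{E:main}
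	du=\big(\nu u_{xx}+H(u_x)\big)\,dt+\eps\,dW^\delta \quad\text{in } \TT\times(0,T] \quad\text{and}\quad u(\cdot,0)=u_0 \quad\text{on }\TT,
\end{equation}
where $\TT=\RR/\ZZ$, $H\in C(\RR)$, $u_0\in C(\TT)$, $\eps>0$, and $\nu,\delta\ge0$. The signal is built from a space-time white noise $\xi$ on $\TT\times\RR$ by
\[
	W(x,t):=\sum_{l\in2\pi\ZZ\setminus\{0\}}\frac{e^{ilx}}{il}\,\beta_l(t),\qquad \beta_l(t):=\int_0^t\!\!\int_\TT e^{-ily}\,\xi(dy,dr).
\]
It is Brownian in $t$ and locally Brownian in $x$. We set $W^0=W$ and, for $\delta>0$, we let $W^\delta$ be the convolution of $W$ in $x$ with $\delta^{-1}\rho(\cdot/\delta)$, where $\rho$ is a fixed smooth, compactly supported probability density. The regularization scale $\lambda:=\max(\nu,\delta)$ is always positive. Our goal is to determine what the noise does to the Hamiltonian as $\lambda\to0$.

When $\nu=0$, \eqref{E:main} is a pathwise Hamilton-Jacobi equation in the sense of Lions and Souganidis \cite{LS1,Snotes}, with infinitely many space-dependent Hamiltonians. For Lipschitz $H$, the equation $du=H(u_x)\,dt+dV$ is well understood in two regimes. If $V\in W^{1,1}_tC_x$, it falls under the classical theory of viscosity solutions. If $V\in C_tC^1_x$, it reduces to that theory once $V$ is subtracted from $u$.

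Lions, Seeger, and Souganidis \cite{LSS} showed how to interpolate between two such regimes when the Hamiltonian multiplying the signal does not depend on $x$. They found that, at the edge of the interpolation range, signals that tend to $0$ can leave a trace in the limit \cite[Theorem 1.7]{LSS}. They asked whether continuity can be restored by recording additional quantities, as in the theory of rough paths \cite[Question 3]{LSS}, and they left the space-dependent case open.

For an additive signal that is Brownian in time and has spatial regularity $\vartheta$, the edge is $\vartheta=1/2$. Indeed, the component of the signal at length scale $2^{-k}$ splits into two parts whose norms in the two spaces above are of order $2^{k(1/2-\vartheta)}$, up to logarithms. The field $W$ lies exactly at this edge, and all scales contribute equally.

The results that we know at this regularity are variational and, for the most part, quadratic. The exponent $4/3$ and the length $\exp(\eps^{-4/3})$ go back to Leighton and Shor \cite{LeSh} for matchings, and to Grinstein and Ma \cite{GM} and Ding and Wirth \cite{DW} for the random field Ising model. Dembin, Elboim, and Peled \cite{DEP} determined the fluctuation exponents of the quadratic problem. The closest work is that of Otto, Palmieri, and Wagner \cite{OPW}, made quantitative in \cite{OP}. They proved that, for a discrete version of $H(p)=p^2/2$, the solution grows at the rate $\kappa\log(1/\lambda)$ for some constant $\kappa\in(0,\oo)$. Their result is recalled in Theorem \ref{T:OPW} and is an input to our proof.

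We show that this one constant governs every Hamiltonian. Given $H\in C(\RR)$ of polynomial growth, let $\bar H=\bar H(p,s)$ be the unique viscosity solution of polynomial growth (see Lemma \ref{L:flow}) of
\begin{equation}\label{E:flow}
	\bar H_s=\kappa\,(\bar H_{pp})^{1/3}\quad\text{in }\RR\times(0,\oo)\quad\text{and}\quad \bar H(\cdot,0)=H \quad\text{on }\RR,
\end{equation}
where the cube root is the real one. Equation \eqref{E:flow} says that the graph of $\bar H(\cdot,s)$ moves with normal velocity $\kappa\,(\text{curvature})^{1/3}$. This is the affine curvature flow of Alvarez, Guichard, Lions, and Morel \cite{AGLM} and Sapiro and Tannenbaum \cite{ST}; see also \cite{AST}.

\subsection{Some representative results}

We begin with two consequences of the main theorem. The first is about the conservation law
\begin{equation}\label{E:SCL}
	w_t+f(w)_x=\nu w_{xx}+\eps\xi\quad\text{in }\TT\times(0,T]\quad\text{and}\quad w(\cdot,0)=w_0 \quad\text{on }\TT,
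\end{equation}
for whose solution theory at fixed $\nu>0$ we refer to \cite{BCJ,Gy}.

\begin{theorem}\label{T:SCL}
Let $f\in C^1(\RR)$ have polynomial growth, let $w_0\in C(\TT)$, and let $w$ be a continuous mild solution of \eqref{E:SCL}. Assume that $\eps,\nu\to0$ and $\eps^{4/3}\log(1/\nu)\to s\in[0,\oo)$. Let $\bar f$ solve \eqref{E:flow} with initial datum $f$, and let $\bar w$ be the entropy solution of
\[
	\bar w_t+\bar f(\bar w,s)_x=0,\qquad \bar w(\cdot,0)=w_0.
\]
Then $\sup_{t\le T}|\int_\TT(w-\bar w)\varphi\,dx|\to0$ in probability for every $\varphi\in C^1(\TT)$.
\end{theorem}

The flow only adds a constant to a quadratic flux, so the effect cannot be seen in the Burgers equation.

In the second result, the flow is explicit.

\begin{theorem}\label{T:eikonal}
If $H(p)=|p|$, then $\bar H(p,s)=\big(p^2+(4\kappa s/3)^{3/2}\big)^{1/2}$. Moreover, as $\delta\to0$,
\[
	\Big(\log\frac1\delta\Big)^{-3/4}\sup_{|\dot\gamma|\le1}\int_0^1W^\delta(\gamma_t,dt)\longrightarrow\Big(\frac{4\kappa}3\Big)^{3/4}\quad\text{in probability}.
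\]
\end{theorem}

The integral is essentially the mass that the white noise gives to the region under the graph of $\gamma$. The order $(\log 1/\delta)^{3/4}$ of such suprema is classical \cite{LeSh,Ta}. The constant was found in \cite{OPW} under a constraint on the Dirichlet energy of $\gamma$, which reduces to the quadratic problem by scaling. The Lipschitz constraint admits no such reduction.

\subsection{The main result: renormalization of the Hamiltonian}

Let $Z$ solve the linear equation $dZ=\nu Z_{xx}\,dt+\eps\,dW^\delta$ with $Z(\cdot,0)=0$. Since $\lambda>0$, $Z_x$ is continuous. A continuous function $u$ is a \emph{solution} of \eqref{E:main} if $v=u-Z$ is a viscosity solution of
\[
	v_t=\nu v_{xx}+H(v_x+Z_x),\qquad v(\cdot,0)=u_0.
\]
There is exactly one solution if, for instance, $H$ is uniformly continuous \cite{CIL}. Uniqueness is not needed below.

\begin{theorem}\label{T:main}
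Let $H\in C(\RR)$ have polynomial growth, let $u_0\in C(\TT)$, $T>0$, and $s\in[0,\oo)$, and let $\bar u$ be the viscosity solution of
\[
	\bar u_t=\bar H(\bar u_x,s)\quad\text{in }\TT\times(0,T]\quad\text{and}\quad\bar u(\cdot,0)=u_0\quad\text{on }\TT.
\]
Assume that
\begin{equation}\label{regime}
	\eps\to0,\qquad\lambda\to0,\qquad\text{and}\qquad\eps^{4/3}\log(1/\lambda)\to s.
\end{equation}
Then, for every $\omega>0$, with probability tending to one, every solution $u$ of \eqref{E:main} satisfies $\|u-\bar u\|_{\oo,\TT\times[0,T]}\le\omega$.
\end{theorem}

The signals $\eps W^\delta$ converge uniformly to $0$, and the number $s$ is the additional quantity that determines the limit of the solutions. In this sense, Theorem \ref{T:main} answers a space-dependent counterpart of the question in \cite{LSS}. It does not address that question in its original, spatially homogeneous form.

The theorem is also a stochastic homogenization result that needs neither convexity nor coercivity, and it gives the effective Hamiltonian explicitly in terms of $\kappa$. For comparison, homogenization under white-in-time forcing is known for convex Hamiltonians and spatially smooth noise \cite{Se}, and it can fail for nonconvex Hamiltonians in two-dimensional random media \cite{Zi,FS}.

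The form of \eqref{E:flow} is explained by symmetry. Formally, the planar vector field $(-H(u_x),u_x)$ has divergence $\eps\xi$, up to its spatial mean, and the law of white noise is invariant under area-preserving linear maps. The same symmetry produces the affine flow in the convex hull peeling of Calder and Smart \cite{CS}.

The proof removes the scales of the noise one band at a time, starting from the finest. A band consists of a number $J$ of dyadic scales that is a power of $\log(1/\eps)$. This is large enough for the asymptotics of \cite{OPW} to apply. It is also small enough that the band changes the slope of the solution by $o(1)$ \emph{everywhere}, although there are exponentially many cells. The band therefore sees only the second-order Taylor polynomial of the current Hamiltonian, which is convex or concave, and it advances \eqref{E:flow} by the time $\eps^{4/3}J\log2$. The argument needs gaps between the bands. These are filled in afterwards, by applying the same estimate to the gaps.

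Two ideas are borrowed. The comparison across one band follows the perturbed test function method and the analysis of monotone schemes \cite{Ev,CDI,BS}. Following an effective coefficient through many weakly coupled scales is familiar from critical parabolic problems \cite{DG,ABK}.

\subsection{Some open questions}

Our results are limited to one space dimension and to the regime \eqref{regime}.

\begin{question}
In dimension $d\ge2$, with a L\'evy Brownian field in space, does $H$ evolve by an equation of the form $\bar H_s=F(D^2\bar H)$?
\end{question}

The missing ingredient is Proposition \ref{P:cell} below for indefinite quadratic forms.

\begin{question}
Is the constant in the exponent of the correlation length of the planar random field Ising model \cite{DW} determined by the extinction time of the Wulff shape under the affine flow?
\end{question}

\subsection{Organization of the paper}

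Section \ref{S:prelim} constructs barriers for \eqref{E:flow} and decomposes the noise. Theorem \ref{T:main} is proved in Section \ref{S:main}, using an estimate for quadratic Hamiltonians that is established in Section \ref{S:quad}. Section \ref{S:examples} contains the proofs of Theorems \ref{T:SCL} and \ref{T:eikonal}. Appendix \ref{S:UV} treats the part of the noise below the scale $\lambda$.

\subsection{Notation}

We write $\br p:=(1+p^2)^{1/2}$ and $\|\cdot\|$ for the supremum norm. Functions on $\TT$ are viewed as periodic functions on $\RR$. Intervals of scale indices consist of integers. Limits are taken along a sequence satisfying \eqref{regime}, and we set
\[
	K:=\lceil(\log\eps)^2\rceil,\qquad P:=\eps^{-4},\qquad\text{and define $n$ by}\quad 2^{-n}<\lambda\le2^{1-n}.
\]
Thus $n\le C\eps^{-4/3}$. Constants $C$ do not depend on $\eps$, $\nu$, $\delta$, or the band under consideration. We write $O(\eps^\oo)$ for a quantity that is smaller than every power of $\eps$, such as $\eps^{-C}2^{-K/3}$. ``With high probability'' means with probability tending to one.

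\section{The flow and the noise}\label{S:prelim}

\subsection{Barriers for the affine flow}

Fix $\bar s>0$ and $m\ge2$. In this subsection, the time variable of the flow is called $\sigma$.

\begin{lemma}\label{L:barrier}
Let $\omega\in(0,1)$, and let $\eta\in(0,\omega)$ be sufficiently small, depending only on $\omega$, $m$, and $\bar s$. For every $H_0\in C_c^\oo(\RR)$, there exist $h_0>0$ and $\Gamma\in C_b^\oo(\RR\times[0,\bar s])$ such that $\Gamma(\cdot,0)=H_0$, $|\Gamma_\sigma-\kappa\Gamma_{pp}^{1/3}|\le\omega$, and the function
\[
	G(p,\sigma):=\Gamma(p,\sigma)+3\omega\sigma+\eta(1+2\sigma)\br p^m
\]
satisfies, for all $p\in\RR$, $0<h\le h_0$, and $0\le\sigma\le\bar s-h$,
\begin{equation}\label{strict}
	\frac{G(p,\sigma+h)-G(p,\sigma)}h\ge\kappa\Big(\max_{|y|\le h_0}G_{pp}(p+y,\sigma)+\eta\Big)^{1/3}+\eta\br p^m.
\end{equation}
\end{lemma}

We call such a function $G$ a \emph{barrier}.

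\begin{proof}
Set $R:=\|H_0''\|$, and choose a smooth $g$, with $g'$ bounded between two positive constants, such that $|g(z)-\kappa z^{1/3}|\le\omega$ for $|z|\le R$. The uniformly parabolic equation $z_\sigma=g(z)_{pp}$ with $z(\cdot,0)=H_0''$ has a solution in $C_b^\oo$, and $|z|\le R$; see \cite[Chapter V]{LSU}. The function $\Gamma:=H_0+\int_0^\sigma g(z)$ satisfies $\Gamma_{pp}=z$, and hence has the first two properties.

If $h_0\le1$ and $h_0\|\Gamma_{ppp}\|\le\eta$, then, for some $C_1=C_1(m,\bar s)$,
\[
	\max_{|y|\le h_0}G_{pp}(p+y,\sigma)+\eta\le\Gamma_{pp}(p,\sigma)+C_1\eta\br p^{m-2}.
\]
We claim that, for $\eta$ small,
\[
	2\kappa\big(C_1\eta\br p^{m-2}\big)^{1/3}\le\omega+\eta\br p^m\quad\text{for all }p.
\]
For $\br p\ge R_1$, the left-hand side is at most $2\kappa(C_1/R_1^2)^{1/3}(1+\eta\br p^m)$, which suffices if $R_1$ is large. For $\br p\le R_1$, it tends to $0$ with $\eta$.

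Since $(y+z)^{1/3}\le y^{1/3}+2z^{1/3}$ for $y\in\RR$ and $z\ge0$, the right-hand side of \eqref{strict} is at most $\Gamma_\sigma+2\omega+2\eta\br p^m=G_\sigma-\omega$. It remains to decrease $h_0$ so that $h_0\|\Gamma_{\sigma\sigma}\|\le\omega$.
\end{proof}

If $H$ is continuous and $H(p)=O(|p|^{m-1})$, then, for every $\eta'>0$, cutting off and mollifying produces $H_0\in C_c^\oo(\RR)$ with $|H-H_0|\le\eta'\br p^m$.

\begin{lemma}\label{L:flow}
Let $H\in C(\RR)$ satisfy $H(p)=O(|p|^{m-1})$. Then \eqref{E:flow} has a unique viscosity solution $\bar H$ of polynomial growth on $\RR\times[0,\bar s]$. If $G$ is a barrier with $|H-H_0|\le\eta\br p^m$, then, for some $C=C(\bar s)$,
\begin{equation}\label{sandwich}
	\bar H\le G\le\bar H+C\omega\br p^m.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{strict}, $G$ is a strict classical super-solution with $G(\cdot,0)\ge H$. The same computation shows that $G^-:=2\Gamma-G$ is a strict classical sub-solution with $G^-(\cdot,0)\le H$. Moreover, $0\le G-G^-\le C\omega\br p^m$.

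If $\tilde G$ is another such barrier, then $G^--\tilde G\to-\oo$ as $|p|\to\oo$, and the maximum principle gives $G^-\le\tilde G$. Hence the functions $\Gamma$ converge locally uniformly as $\omega\to0$. The limit is a viscosity solution, and it lies between $G^-$ and $G$. Any viscosity solution that is $o(|p|^m)$ lies between $G^-$ and $G$ for the same reason. Uniqueness follows because $m$ may be taken arbitrarily large.
\end{proof}

\subsection{The layers of the noise}

Fix an even probability density $\theta\in C_c^\oo((-\frac14,\frac14))$ whose Fourier transform takes values in $[0,1]$. Set $\theta_k:=2^k\theta(2^k\cdot)$, and let $\psi$ be the compactly supported primitive of $\theta_1-\theta_0$. For $k\ge0$, the $k$-th layer of the noise is
\begin{equation}\label{layer}
	W_k(x,t):=(\theta_{k+1}-\theta_k)*W(x,t)=\int_0^t\!\!\int_\RR\psi(2^k(x-y))\,\xi(dy,dr).
\end{equation}
We split it between the two classical regimes by writing
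\begin{gather*}
	Y_k(x,t):=\eps2^k\int_0^{2^{-k}}\big(W_k(x,t)-W_k(x,t-r)\big)\,dr,\\
	A_k:=\partial_xY_k,\qquad B_k(x,t):=\eps2^k\big(W_k(x,t)-W_k(x,t-2^{-k})\big),
\end{gather*}
so that
\begin{equation}\label{gauge}
	\eps\,dW_k=dY_k+B_k\,dt.
\end{equation}
For a set $S$ of indices, $W_S$, $Y_S$, $A_S$, and $B_S$ denote the corresponding sums over $k\in S$.

Let $\mcl E$ be the event that, for all $k<n$, $j\in\{0,1,2\}$, $x\in\TT$, and $t,t'\in[-1,T+1]$ with $|t-t'|\le2^{-k}$,
\begin{equation}\label{event}
	\eps\,\big|\partial_x^jW_k(x,t)-\partial_x^jW_k(x,t')\big|\le\eps^{1/4}\,2^{(j-1)k}\big(2^k|t-t'|\big)^{1/3}.
\end{equation}

\begin{lemma}\label{L:event}
For small $\eps$, $\PP(\mcl E^c)\le\exp(-\eps^{-7/5})$. On $\mcl E$, for $k<n$, $t,t'\in[0,T+1]$, and $X_k\in\{A_k,B_k\}$,
\begin{equation}\label{bounds}
	\begin{gathered}
	|Y_k|\le\eps^{1/4}2^{-k},\qquad|X_k|\le\eps^{1/4},\qquad|\partial_xX_k|\le\eps^{1/4}2^k,\\
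	|X_k(x,t)-X_k(x,t')|\le2\eps^{1/4}\big(2^k|t-t'|\big)^{1/3}.
	\end{gathered}
\end{equation}
In particular, $|A_S|+|B_S|\le\eps^{-2}$ for every $S\subset[0,n)$.
\end{lemma}

\begin{proof}
By \eqref{layer}, the fields $2^k\big(W_k(x_0+2^{-k}x,t_0+2^{-k}t)-W_k(x_0+2^{-k}x,t_0)\big)$ are Gaussian, smooth in $x$, and Brownian in $t$, with bounds independent of $k$, $x_0$, and $t_0$. Their $C^{1/3}_tC^2_x$-norms on $[0,1]\times[0,2]$ therefore have uniformly Gaussian tails. A union bound gives $\PP(\mcl E^c)\le C4^n\exp(-\eps^{-3/2}/C)$, and $n\le C\eps^{-4/3}$. The bounds \eqref{bounds} follow directly from \eqref{event}.
\end{proof}

\subsection{Auxiliary equations}

Let $\Pi$ be the projection of $\RR$ onto $[-2P,2P]$. Given a locally Lipschitz function $F$, a set $S\subset[0,n)$, and a Lipschitz datum $u_0$, let $U[F,S]$ be the viscosity solution of
\begin{equation}\label{E:aux}
	v_t=F\big(\Pi(v_x+A_S)\big)+B_S\quad\text{in }\TT\times(0,T+1]\quad\text{and}\quad v(\cdot,0)=u_0.
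\end{equation}
We write $U_0[F,S]$ when the datum is $0$.

The Hamiltonian in \eqref{E:aux} is globally Lipschitz in the slope, so two standard facts apply \cite{CIL,CL}. First, the comparison principle holds, both globally and in the backward cones $\{|x-x_0|\le\Lambda(t_0-t)\}$, where $\Lambda$ is a Lipschitz constant of $F\circ\Pi$. Second, if $S$ and $S'$ are disjoint and $F(\Pi(p+y))\le F'(\Pi p)+F''(\Pi y)$ for all $p,y\in\RR$, then
\begin{equation}\label{sum}
	U[F,S\cup S']\le U[F',S]+U_0[F'',S'].
\end{equation}
Indeed, doubling the variables shows that $U[F,S\cup S']-U[F',S]$ is a sub-solution of the equation for $U_0[F'',S']$.

\section{The main result}\label{S:main}

A \emph{band} is an interval $I=[k,k+J)\subset[3K,n)$ with $J\in\{K^2,K^3\}$. With it we associate
\[
	\tau:=2^{K-k},\qquad t_j:=j\tau,\qquad\text{and}\qquad h:=\eps^{4/3}J\log2.
\]
For $c\in\RR$ and $a\ne0$, let $q$ solve the cell problem
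\begin{equation}\label{E:cell}
	dq=\Big(cq_x+\frac a2q_x^2\Big)dt+\eps\,dW_I\quad\text{in }\TT\times(t_j,t_{j+1}]\quad\text{and}\quad q(\cdot,t_j)=0.
\end{equation}
By \eqref{gauge}, this means that $z=q-Y_I$ is the viscosity solution of
\[
	z_t=c(z_x+A_I)+\frac a2(z_x+A_I)^2+B_I,\qquad z(\cdot,t_j)=-Y_I(\cdot,t_j).
\]
The next result is proved in Section \ref{S:quad}.

\begin{proposition}\label{P:cell}
Fix $\eta\in(0,1)$ and $C_*>0$. With high probability, for all bands $I$, all $t_j\in[0,T]$, and all $c\in\eps^2\ZZ$ and $a\in\eta(\ZZ+\frac12)$ with $|c|,|a|\le\eps^{-C_*}$, the solution of \eqref{E:cell} satisfies
\[
	\|q_x\|\le\eps^{1/10}\qquad\text{and}\qquad\big\|q(\cdot,t_{j+1})-\kappa a^{1/3}h\tau\big\|\le o(1)\,|a|^{1/3}h\tau,
\]
where $o(1)$ is deterministic and uniform in these parameters.
\end{proposition}

The following lemma exchanges one band of the noise for one step of the flow.

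\begin{lemma}\label{L:step}
Let $G$ be a barrier and let $u_0$ be Lipschitz. With high probability, for every band $I=[k,k+J)$, every $S\subset[0,k-3K]$, and every $\sigma\in[0,\bar s-h]$,
\[
	U[G(\cdot,\sigma),S\cup I]\le U[G(\cdot,\sigma+h),S]+\eps^2\quad\text{on }\TT\times[0,T].
\]
\end{lemma}

\begin{proof}
We work on $\mcl E$ and on the event of Proposition \ref{P:cell} with $C_*=4m$. Write $G^0=G(\cdot,\sigma)$, $G^1=G(\cdot,\sigma+h)$, $u=U[G^0,S\cup I]$, $v=U[G^1,S]$, $A=A_S$, and $B=B_S$. Let $\Lambda=CP^{m-1}\ge1$ be a bound for $|G_p|$ on $[-2P,2P]$, and set
\[
	r:=2^{2K-k}\qquad\text{and}\qquad\phi(z):=P\sqrt{z^2+r^2}.
\]
We prove by induction on $j$ that
\begin{equation}\label{induction}
	u(x,t_j)\le v(y,t_j)+\phi(x-y)\quad\text{for all }x,y\in\RR.
\end{equation}
This holds for $j=0$, because $P$ exceeds the Lipschitz constant of $u_0$. Assume that it holds at some $t_j\le T$, fix $x_0,y_0\in\RR$, and set $p:=\phi'(x_0-y_0)\in(-P,P)$.

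{\it Step 1: reduction to affine data.} Define
\[
	M^+:=\max_{|x-x_0|\le\Lambda\tau}\big(u(x,t_j)-p(x-x_0)\big),\qquad M^-:=\min_{|y-y_0|\le\Lambda\tau}\big(v(y,t_j)-p(y-y_0)\big).
\]
Since $\phi''\le P/r$ and $\tau/r=2^{-K}$, \eqref{induction} and Taylor's formula give
\begin{equation}\label{affine}
	M^+-M^-\le\phi(x_0-y_0)+O(\eps^\oo)\,\tau.
\end{equation}
Consider the two backward cones of slope $\Lambda$ with vertices $(x_0,t_{j+1})$ and $(y_0,t_{j+1})$ and bases at time $t_j$. Set $A^*:=A(x_0,t_j)$, $B^*:=B(x_0,t_j)$, and $p':=p+A^*$, and let $\Omega$ be the maximum of $|A-A^*|+|B-B^*|$ over both cones. All the slopes at which $G$ is evaluated below lie in $[-2P,2P]$.

{\it Step 2: the two evolutions.} Comparing $v$ with an affine sub-solution in the second cone yields
\begin{equation}\label{vlower}
	v(y_0,t_{j+1})\ge M^-+\tau\big(G^1(p')+B^*-\Lambda\Omega\big).
\end{equation}
Next, choose $c\in\eps^2\ZZ$ with $|c-G^0_p(p')|\le\eps^2$, and $a\in\eta(\ZZ+\frac12)$ with
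\[
	0\le a-\max_{|y|\le h_0}G^0_{pp}(p'+y)\le\eta.
\]
Then $|c|\le CP^{m-1}$, $|a|\le C\br{p'}^{m-2}$, and
\[
	G^0(p'+y)\le G^0(p')+cy+\frac a2y^2+\eps^2\quad\text{for }|y|\le\eps^{1/10}.
\]
Let $q$ solve \eqref{E:cell}. Since $\|q_x\|\le\eps^{1/10}$, the spatial derivative of any test function touching $q-Y_I$ lies within $\eps^{1/10}$ of $-A_I$. It follows that
\[
	M^++\|Y_I\|+p(x-x_0)+(t-t_j)\big(G^0(p')+B^*+\eps^2+\Lambda\Omega\big)+q-Y_I
\]
is a super-solution of the equation for $u$ in the first cone, and it dominates $u$ on the base. By \eqref{bounds}, $\|Y_I\|\le2^{-k}=O(\eps^\oo)\tau$. Proposition \ref{P:cell} thus gives
\begin{equation}\label{uupper}
	u(x_0,t_{j+1})\le M^++\tau\Big(G^0(p')+B^*+\kappa a^{1/3}h+o(1)|a|^{1/3}h+2\eps^2+\Lambda\Omega\Big).
\end{equation}

{\it Step 3: conclusion.} By \eqref{strict}, $G^1(p')-G^0(p')\ge h\big(\kappa a^{1/3}+\eta\br{p'}^m\big)$. Together with \eqref{affine}, \eqref{vlower}, and \eqref{uupper}, this shows that
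\[
	u(x_0,t_{j+1})-v(y_0,t_{j+1})-\phi(x_0-y_0)\le\tau\Big(-\frac\eta2h\br{p'}^m+3\eps^2+2\Lambda\Omega\Big).
\]
Recall that $h\ge\eps^{4/3}$.

If $|x_0-y_0|\le r$, then both cones lie within distance $2r$ of $x_0$ in space. Since $S\subset[0,k-3K]$, \eqref{bounds} gives $\Omega\le C(2^{-K}+2^{-2K/3})$, and so $\Lambda\Omega=O(\eps^\oo)$.

If $|x_0-y_0|>r$, then $|p|\ge P/\sqrt2$, and hence $|p'|\ge P/2$, while $\Lambda\Omega\le CP^{m-1}\eps^{-2}=C\eps^2P^m$.

In both cases the right-hand side is negative for small $\eps$, which completes the induction.

Finally, let $t\in[t_j,t_{j+1}]$ and take $x_0=y_0$, so that $p=0$. Comparison with the functions $M^\pm\pm C\Lambda\eps^{-2}(t-t_j)$ and \eqref{affine} give
\[
	u(x_0,t)-v(x_0,t)\le Pr+C\Lambda\eps^{-2}\tau.
\]
This is $O(\eps^\oo)$, because $k\ge3K$.
\end{proof}

\begin{lemma}\label{L:separated}
Let $G$ be a barrier and let $u_0$ be Lipschitz. Suppose that $S$ is a union of bands at mutual distance at least $3K$, and that $\sigma:=\eps^{4/3}|S|\log2\le\bar s$. Then, with high probability,
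\[
	U[G(\cdot,0),S]\le U[G(\cdot,\sigma),\emptyset]+o(1)\quad\text{on }\TT\times[0,T].
\]
\end{lemma}

\begin{proof}
Apply Lemma \ref{L:step} to the bands of $S$ in decreasing order of $k$. The total error is at most $n\eps^2\le C\eps^{2/3}$.
\end{proof}

The next lemma removes the viscosity and introduces the truncation $\Pi$.

\begin{lemma}\label{L:viscosity}
Let $F\in C^1(\RR)$ satisfy $|F_p|\le C\br p^{m-1}$, let $\eta'>0$, and let $u_0$ be Lipschitz. Assume that $n\ge K$ and $S\subset[0,n-K)$. On $\mcl E$ and for small $\eps$, every continuous sub-solution of
\[
	v_t=\nu v_{xx}+F(v_x+A_S)+B_S
\]
with $v(\cdot,0)\le u_0$ satisfies $v\le U[F+\eta'\br\cdot^m,S]+O(\eps^\oo)$.
\end{lemma}

\begin{proof}
Set $w:=U[F+\eta'\br\cdot^m,S]$, $r:=2^{K/2-n}$, and $\phi(z):=P\sqrt{z^2+r^2}$. The equation for $w$ is of first order. Thus the usual doubling of variables gives $v(x,t)\le w(y,t)+\phi(x-y)$, provided that, for all $x$, $y$, and $t$, and with $p=\phi'(x-y)$,
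\[
	\nu\phi''(x-y)+F(p+A_S(x,t))-F(p+A_S(y,t))+B_S(x,t)-B_S(y,t)<\eta'\br{p+A_S(y,t)}^m.
\]
The first term is at most $\nu P/r\le2P2^{-K/2}$. If $|x-y|\le r$, then, by \eqref{bounds}, the other terms on the left add up to at most $CP^{m-1}2^{n-K}r=O(\eps^\oo)$. If $|x-y|>r$, they add up to at most $CP^{m-1}\eps^{-2}$, while the right-hand side is at least $\eta'(P/2)^m$. The inequality therefore holds for small $\eps$. To conclude, take $x=y$ and note that $\phi(0)=Pr=O(\eps^\oo)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
The function $-u$ solves \eqref{E:main} with $-H(-\,\cdot)$, $-u_0$, and $-W$ in place of $H$, $u_0$, and $W$. The flow \eqref{E:flow} commutes with this change, because the cube root is odd. It therefore suffices to bound $u$ from above. We only use that $u$ is a sub-solution with $u(\cdot,0)\le u_0$, so, after increasing $u_0$ slightly, we may assume that $u_0$ is Lipschitz.

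Fix $m\ge2$ with $H(p)=O(|p|^{m-1})$, set $\bar s:=s+1$, and let $\omega\in(0,1)$. Take $\eta$ as in Lemma \ref{L:barrier}, set $\eta':=16^{-m}\eta$, and choose $H_0\in C_c^\oo(\RR)$ with $|H-H_0|\le\eta'\br p^m$. Let $G$ be the corresponding barrier, and let $L:=\|H_0'\|$.

Starting from $3K$, place consecutive bands, of lengths alternately $K^3$ and $K^2$, for as long as they fit in $[3K,n-K)$. Let $S_1$ be the union of the long bands, $S_2$ the union of the short ones, and $S:=S_1\cup S_2$. At most $5K^3$ indices in $[0,n)$ lie outside $S$. By \eqref{regime},
\[
	\sigma_1:=\eps^{4/3}|S_1|\log2\to s\qquad\text{and}\qquad\sigma_2:=\eps^{4/3}|S_2|\log2\to0.
\]
All the statements below hold with high probability and uniformly on $\TT\times[0,T]$.

{\it Step 1: change of unknown.} We have $W^\delta=\theta_0*W+W_{[0,n)}+R$, where $R:=W^\delta-\theta_n*W$. Let $Y^*$ be the stationary solution of
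\begin{equation}\label{E:UV}
	dY^*=\big(\nu Y^*_{xx}-\lambda^{-1}Y^*\big)\,dt+\eps\,dR,
\end{equation}
and set $Y:=\eps\,\theta_0*W+Y_{[0,n)}+Y^*$. By \eqref{gauge}, $Z-Y$ is a classical solution of a linear equation without noise. Therefore $v:=u-Y$ is a viscosity sub-solution of
\[
	v_t=\nu v_{xx}+H(v_x+Y_x)+B_{[0,n)}+\lambda^{-1}Y^*+\nu(Y-Y^*)_{xx}.
\]
Lemma \ref{L:UV} gives $\|Y^*_x\|+\lambda^{-1}\|Y^*\|=o(1)$. From \eqref{bounds}, $\nu\le2^{1-n}$, and $K^3\eps^{1/4}\to0$, we then obtain
\[
	\|Y\|+\|Y_x-A_S\|+\|B_{[0,n)}-B_S\|+\nu\|(Y-Y^*)_{xx}\|=o(1).
\]
For $|e|\le1$,
\begin{equation}\label{shift}
	H(p+e)\le F_1(p)+L|e|,\qquad\text{where }F_1:=H_0+2^m\eta'\br\cdot^m.
\end{equation}
Hence $v-o(1)(1+t)$ is a sub-solution as in Lemma \ref{L:viscosity}, with $F=F_1$. Setting $F_2:=F_1+\eta'\br\cdot^m$, we conclude that
\begin{equation}\label{step1}
	u\le U[F_2,S]+o(1).
\end{equation}
If $n<K$, which can only happen when $s=0$, then $S=\emptyset$, and \eqref{step1} is instead the classical convergence of the vanishing viscosity method.

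{\it Step 2: the short bands.} We have $|\Pi(p+y)-\Pi p|\le2|\Pi y|$ for all $p$ and $y$. In view of the choice of $\eta'$, this gives
\[
	F_2(\Pi(p+y))\le G(\Pi p,0)+F_3(\Pi y),\qquad\text{where }F_3(y):=2L|y|+|y|^m.
\]
By \eqref{sum},
\begin{equation}\label{step2}
	U[F_2,S]\le U[G(\cdot,0),S_1]+U_0[F_3,S_2].
\end{equation}
Given $\tilde\omega\in(0,1)$, let $\tilde G$ be a barrier associated with $F_3$, $\tilde\omega$, and the exponent $m+1$ as in Lemma \ref{L:flow}. Then $\tilde G(\cdot,0)\ge F_3$ and $\tilde G(0,0)\le2\tilde\omega$. The short bands are at distance at least $K^3$ from each other, so Lemma \ref{L:separated} yields
\[
	U_0[F_3,S_2]\le t\,\tilde G(0,\sigma_2)+o(1)\le2\tilde\omega T+o(1).
\]
Since $\tilde\omega$ is arbitrary, $U_0[F_3,S_2]\le o(1)$.

{\it Step 3: the long bands.} The long bands are at distance at least $K^2\ge3K$ from each other. Lemma \ref{L:separated}, \eqref{step1}, and \eqref{step2} give
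\[
	u\le U[G(\cdot,\sigma_1),\emptyset]+o(1).
\]
The function on the right solves a spatially homogeneous equation, so its slopes are bounded by the Lipschitz constant of $u_0$. On this range of slopes, \eqref{sandwich} gives $G(\cdot,\sigma_1)\le\bar H(\cdot,s)+C\omega+o(1)$, with $C$ independent of $\omega$. Therefore $u\le\bar u+C\omega T+o(1)$, and $\omega$ is arbitrary.
\end{proof}

In view of \eqref{shift}, the same proof applies if $H(u_x)$ is replaced in \eqref{E:main} by $H(u_x+e)$, where $e$ is a continuous random function with $\|e\|\to0$ in probability.

\section{The quadratic problem}\label{S:quad}

This section contains the proof of Proposition \ref{P:cell}. The law of $\xi$ is invariant under translations, the shears $(x,t)\mapsto(x-ct,t)$, and a change of sign. When estimating a single cell problem, we may therefore assume that
\[
	c=0,\qquad j=0,\qquad\text{and}\qquad\eta/2\le a\le\eps^{-C_*}.
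\]
For a field $X$ that is smooth in $x$ and a path $\gamma\in H^1(t_1,t_2)$, we write
\[
	X[\gamma]:=\int_{t_1}^{t_2}X(\gamma_r,dr)=X(\gamma_{t_2},t_2)-X(\gamma_{t_1},t_1)-\int_{t_1}^{t_2}X_x(\gamma_r,r)\,\dot\gamma_r\,dr.
\]
This quantity does not change if a function of $x$ alone is added to $X$. The Lax-Oleinik formula reads
\begin{equation}\label{LO}
	q(x,t)=\sup\Big\{\eps W_I[\gamma]-\frac1{2a}\int_0^t\dot\gamma_r^2\,dr\;:\;\gamma\in H^1(0,t),\ \gamma_t=x\Big\}.
\end{equation}
As is well known (see, for example, \cite{EKMS}), maximizers exist and are $C^1$, $q(\cdot,t)$ is Lipschitz, and $q_x(x,t)=-\dot\gamma_t/a$ at every point of differentiability.

\subsection{The slope}

\begin{lemma}\label{L:slope}
On $\mcl E$ and for small $\eps$, every maximizer in \eqref{LO} with $t\le\tau$ satisfies $|\dot\gamma|\le a\,\eps^{1/10}$. In particular, $\|q_x\|\le\eps^{1/10}$.
\end{lemma}

\begin{proof}
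Let $\gamma$ and $\gamma'$ be two paths on an interval $[t-\ell,t]$ with $\gamma_t=\gamma'_t$. We claim that
\begin{equation}\label{twopaths}
	\eps\big|W_I[\gamma]-W_I[\gamma']\big|\le b(\ell)\int_{t-\ell}^t\big(1+|\dot\gamma|+|\dot\gamma'|\big),\qquad b(\ell):=6\eps^{1/4}\sum_{i\in I}\min(1,2^i\ell)^{1/3}.
\end{equation}
If $2^i\ell\ge1$, then $\eps W_i[\gamma]=Y_i[\gamma]+\int B_i(\gamma_r,r)\,dr$, and \eqref{bounds} gives $\eps|W_i[\gamma]|\le3\eps^{1/4}\int(1+|\dot\gamma|)$. If $2^i\ell<1$, we replace $W_i$ by $W_i-W_i(\cdot,t-\ell)$. The boundary terms for $\gamma$ and $\gamma'$ then agree, and \eqref{event} bounds the integrals. This proves \eqref{twopaths}.

Now let $\gamma$ be a maximizer on $[0,t]$, and set $\ell_i:=2^{-i}t$. Let $\mu_i$ and $e_i$ be the mean and the standard deviation of $\dot\gamma/a$ on $[t-\ell_i,t]$. Comparing $\gamma$ with the constant path, and with the path obtained by replacing $\gamma$ by its chord on $[t-\ell_i,t]$, gives
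\[
	\mu_0^2+e_0^2\le2b(\ell_0)\big(a^{-1}+|\mu_0|+e_0\big)\qquad\text{and}\qquad e_i^2\le2b(\ell_i)\big(a^{-1}+2|\mu_i|+e_i\big).
\]
Hence $|\mu_0|\le Cb(\ell_0)^{1/2}$ and, as long as $|\mu_i|\le1$, we have $|\mu_{i+1}-\mu_i|\le\sqrt2\,e_i\le Cb(\ell_i)^{1/2}$.

We always have $b\le6\eps^{1/4}J$, and $b(\ell_i)$ decays geometrically once $\ell_i\le2^{-k-J}$, which happens after at most $J+K$ steps. Thus
\[
	\sum_{i\ge0}b(\ell_i)^{1/2}\le C\eps^{1/8}J^{3/2}=o(\eps^{1/10}).
\]
By induction, $|\mu_i|\le\eps^{1/10}$ for all $i$, and so $|\dot\gamma_t|\le a\eps^{1/10}$. The same bound holds at earlier times, because the restriction of $\gamma$ to $[0,t']$ is again a maximizer.
\end{proof}

\subsection{A discrete problem}

Let $(\mcl B_i)_{i\ge0}$ be independent, two-sided, standard Brownian motions with $\mcl B_i(0)=0$. For $\bx=(x_0,\dots,x_N)$, set
\[
	\mcl B(\bx):=\sum_{i=0}^{N-1}\mcl B_i(x_i)\qquad\text{and}\qquad\mcl D(\bx):=\frac12\sum_{i=0}^{N-1}(x_{i+1}-x_i)^2.
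\]
The following result defines the constant $\kappa$ in \eqref{E:flow}.

\begin{theorem}[{Otto, Palmieri, and Wagner \cite[Theorem 2]{OPW}}]\label{T:OPW}
Let $\bx^*$ be the almost surely unique maximizer of $\mcl B-\mcl D$ under the constraint $x_0=x_N=0$. There exists $\kappa\in(0,\oo)$ such that, as $N\to\oo$ along the powers of $2$,
\[
	\frac{\mcl B(\bx^*)-\mcl D(\bx^*)}{N\log N}\to\kappa\qquad\text{and}\qquad\frac{\mcl D(\bx^*)}{N\log N}\to\frac\kappa3\qquad\text{in }L^1(\PP).
\]
\end{theorem}

Freeing the initial point does not increase the leading order.

\begin{lemma}\label{L:free}
As $N\to\oo$ along the powers of $2$,
\[
	f_N:=\EE\sup_{x_N=0}(\mcl B-\mcl D)(\bx)\le(\kappa+o(1))N\log N.
\]
\end{lemma}

\begin{proof}
Let $p_N$ be the expected maximum in Theorem \ref{T:OPW}, and let $M\ge1$ be such that $M+1$ is a power of $2$. We construct a competitor for $p_{(M+1)N}$.

On the last $N$ steps, we use a maximizer $\bx$ of $\mcl B-(1+M^{-1})\mcl D$ with free initial point and terminal point $0$. By Brownian scaling, the expected value of this maximum is $(1+M^{-1})^{-1/3}f_N$. The initial point $z$ of $\bx$ satisfies $z^2\le2N\mcl D(\bx)$, and it is independent of the Brownian motions of the first $MN$ steps.

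On those steps, we take the straight line from $0$ to $z$, and we add to it $M$ consecutive pinned maximizers for the Brownian motions recentered along the line. Given $z$, the expected contribution of this part is
\[
	Mp_N-\frac{z^2}{2MN}\ge Mp_N-M^{-1}\mcl D(\bx).
\]
Consequently, $p_{(M+1)N}\ge Mp_N+(1+M^{-1})^{-1/3}f_N$. Apply Theorem \ref{T:OPW}, and then let $M\to\oo$.
\end{proof}

\subsection{The growth rate}

We use two classical facts about a separable Gaussian family, not necessarily centered, with an almost surely finite supremum. First, if all the variances are at most $\varsigma^2$, then the supremum deviates from its mean by more than $z$ with probability at most $2\exp(-z^2/2\varsigma^2)$ \cite[Section 7.1]{Le}. Second, by the Sudakov-Fernique inequality \cite[Theorem 2.2.3]{AT}, the expected supremum does not decrease if the means are kept fixed and the variances of all the increments are increased.

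By \eqref{layer}, $\eps W_I[\gamma]$ has variance at most $C\eps^2\tau2^{-k}$ for every path $\gamma$ on $[0,\tau]$. Thus, for small $\eps$,
\begin{equation}\label{conc}
	\PP\Big(|q(0,\tau)-\EE q(0,\tau)|>K^{-1}a^{1/3}h\tau\Big)\le2\exp(-\eps2^K).
\end{equation}

\begin{lemma}\label{L:mean}
Uniformly in $I$ and $a$, $\EE q(0,\tau)=(\kappa+o(1))\,a^{1/3}h\tau$.
\end{lemma}

\begin{proof}
For any $\ell>0$, let us measure time in units of $\ell$, space in units of $(\eps a)^{2/3}\ell$, and $q$ in units of $\eps^{4/3}a^{1/3}\ell$. By the scaling of white noise, both coefficients $\eps$ and $a$ in \eqref{LO} then become $1$. We call these the units associated with $\ell$.

{\it Step 1: the upper bound.} Take $\ell:=2^{-k-J-K}$ and $N:=\tau/\ell=2^{J+2K}$, and define
\[
	\hat q:=\sup_{x_N=0}\sum_{i=0}^{N-1}\Big(\eps W_I(x_i,(i+1)\ell)-\eps W_I(x_i,i\ell)-\frac{(x_{i+1}-x_i)^2}{2a\ell}\Big).
\]
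Let $\gamma$ be a maximizer for $q(0,\tau)$, and set $x_i=\gamma_{i\ell}$. On the $i$-th interval, we replace $W_I$ by $W_I-W_I(\cdot,(i+1)\ell)$. By \eqref{event} and Lemma \ref{L:slope}, on $\mcl E$, $\eps W_I[\gamma]$ differs from the sum of the noise terms in $\hat q$ by at most $C2^{-K/3}\int|\dot\gamma|=O(\eps^\oo)\tau$. Passing to the sampled path does not increase the kinetic term. Hence $q(0,\tau)\le\hat q+O(\eps^\oo)\tau$ on $\mcl E$. Since $\hat q$ also satisfies \eqref{conc}, it follows that
\[
	\EE q(0,\tau)\le\EE\hat q+o(1)\,a^{1/3}h\tau.
\]
The Fourier transform of $\theta_{k+J}-\theta_k$ takes values in $[-1,1]$, and therefore
\[
	\EE|W_I(x,\ell)-W_I(y,\ell)|^2\le\EE|W(x,\ell)-W(y,\ell)|^2\le\ell|x-y|\quad\text{for all }x,y\in\RR.
\]
The Sudakov-Fernique inequality, applied in the units associated with $\ell$, and Lemma \ref{L:free} give
\[
	\EE\hat q\le\eps^{4/3}a^{1/3}\ell f_N\le(\kappa+o(1))\,\eps^{4/3}a^{1/3}\tau\log N.
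\]
This is the upper bound, because $\log N=(J+2K)\log2$ and $K=o(J)$.

{\it Step 2: the lower bound.} Now take $\ell:=2^{K-k-J}$ and $N:=2^{J-2K}$, so that $N\ell$ divides $\tau$, and pass to the units associated with $\ell$. The widths $2^{-k-J}$ and $2^{-k}$ of the two mollifiers become
\[
	w_1=2^{-K}(\eps a)^{-2/3}\le1\qquad\text{and}\qquad w_2=N2^K(\eps a)^{-2/3}\ge N\log N.
\]
The kernel in \eqref{layer} has compact support, and $2^{-k}$ is much smaller than the period. After enlarging the probability space, we may thus assume that, for $|x|\le w_2$, the rescaled field $W_I$ equals $X_1-X_2$. Here $X_i$ is the convolution in $x$ of $w_i^{-1}\theta(\cdot/w_i)$ with a Brownian sheet $\mcl W$ on the line.

It is enough to construct a random path $\gamma$ on $[0,N]$, with $\gamma_0=\gamma_N=0$ and $|\gamma|\le w_2$, such that
\begin{equation}\label{competitor}
	\EE\Big[X_1[\gamma]-X_2[\gamma]-\frac12\int_0^N\dot\gamma^2\Big]\ge(\kappa-o(1))N\log N.
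\end{equation}
Indeed, concatenating $\tau/(N\ell)$ such paths and returning to the original units gives $\EE q(0,\tau)\ge(\kappa-o(1))\eps^{4/3}a^{1/3}\tau(J-2K)\log2$.

Set $\mcl B_i:=\mcl W(\cdot,i+1)-\mcl W(\cdot,i)$, and let $\bx^*$ be as in Theorem \ref{T:OPW}. Let $\mcl G$ be the event that
\begin{gather*}
	(\mcl B-\mcl D)(\bx^*)\ge(\kappa-o(1))N\log N,\qquad\mcl D(\bx^*)\le\kappa N\log N,\qquad\text{and}\\
	|\mcl B_i(x)-\mcl B_i(y)|\le C\sqrt{(1+|x-y|)\log N}\quad\text{for all }i<N\text{ and }|x|,|y|\le N^2.
\end{gather*}
By Theorem \ref{T:OPW} and a union bound, $\PP(\mcl G)\to1$ for a suitable choice of $o(1)$ and $C$. Let $\gamma$ be the linear interpolation of $\bx^*$ on $\mcl G$, and let $\gamma=0$ on $\mcl G^c$. Then $\gamma$ is a function of $(\mcl B_i)_{i<N}$, and
\[
	\|\gamma\|\le\int_0^N|\dot\gamma|\le CN\sqrt{\log N}\le\min(w_2,N^2-1).
\]
Since $\EE X_i[0]=0$, we may estimate $X_i[\gamma]-X_i[0]$ in place of $X_i[\gamma]$.

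Given $(\mcl B_i)_{i<N}$, the conditional expectation of $\mcl W$ is affine in time on each interval $[i,i+1]$. Write $\mcl B_i^1$ for the convolution of $\mcl B_i$ with $w_1^{-1}\theta(\cdot/w_1)$. On $\mcl G$,
\begin{align*}
	\EE\big[X_1[\gamma]-X_1[0]\,\big|\,(\mcl B_i)_{i<N}\big]&=\sum_{i=0}^{N-1}\int_0^1\big(\mcl B^1_i(\gamma_{i+r})-\mcl B^1_i(0)\big)\,dr\\
	&\ge\mcl B(\bx^*)-C\sqrt{\log N}\sum_{i=0}^{N-1}\big(1+|x^*_{i+1}-x^*_i|\big)^{1/2}\\
	&\ge\mcl B(\bx^*)-CN(\log N)^{3/4},
\end{align*}
where the last line uses H\"older's inequality and the bound on $\mcl D(\bx^*)$. On the other hand, $X_2[\gamma]-X_2[0]=-\int\partial_xX_2(\gamma_r,r)\dot\gamma_r\,dr$, and so, by scaling,
\[
	\EE\big|X_2[\gamma]-X_2[0]\big|\le CN\sqrt{\log N}\;\EE\sup_{|x|\le w_2,\ t\le N}|\partial_xX_2|\le CN\sqrt{\log N}\sqrt{N/w_2}\le CN.
\]
Since $\frac12\int\dot\gamma^2=\mcl D(\bx^*)$ on $\mcl G$, these estimates prove \eqref{competitor}.
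\end{proof}

\begin{proof}[Proof of Proposition \ref{P:cell}]
There are at most $\eps^{-C}2^n$ choices of $(I,j,c,a)$. By the invariance noted at the beginning of this section and by Lemmas \ref{L:event} and \ref{L:slope}, each of them violates the slope bound with probability at most $\exp(-\eps^{-7/5})$.

For each fixed $x$, Lemma \ref{L:mean} and \eqref{conc} give the required estimate for $q(x,t_{j+1})$ outside an event of probability $2\exp(-\eps2^K)$. We apply this at the points of a grid in $\TT$ of mesh at most $\eps^2\tau$, which needs no more than $C\eps^{-2}2^n$ points. The slope bound extends the estimate to all $x$, because $\eps^2=o(h)$. Since $n\le C\eps^{-4/3}$, the total probability of failure tends to $0$.
\end{proof}

\section{The conservation law and the eikonal equation}\label{S:examples}

\begin{proof}[Proof of Theorem \ref{T:SCL}]
Set $p_0:=\int_\TT w_0$, and let $u_0$ be a primitive of $w_0-p_0$. Let $v$ solve the linear equation $v_t=\nu v_{xx}-f(w)$ with $v(\cdot,0)=u_0$, and set $u:=v+Z$, where $Z$ corresponds to $\delta=0$. Uniqueness for the heat equation gives
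\[
	w=u_x+p_0+\eps\beta_0(t).
\]
Hence $u$ solves \eqref{E:main} with $H(u_x+\eps\beta_0)$ in place of $H(u_x)$, where $H(p):=-f(p+p_0)$. By Theorem \ref{T:main} and the remark that follows its proof, $u$ converges uniformly, in probability, to the solution of $\bar u_t+\bar f(\bar u_x+p_0,s)=0$.

It remains to note that $\bar u_x+p_0=\bar w$. This is classical for smooth fluxes. It extends to continuous fluxes by approximation, in view of the uniqueness of entropy solutions in one dimension \cite{KP}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:eikonal}]
If $\bar H=(p^2+r(s)^2)^{1/2}$, then $\bar H_s=rr'/\bar H$ and $(\bar H_{pp})^{1/3}=r^{2/3}/\bar H$. Thus \eqref{E:flow} reduces to $r'=\kappa r^{-1/3}$ with $r(0)=0$, whose solution is $r(s)=(4\kappa s/3)^{3/4}$.

Now take $\nu=0$, $u_0=0$, and $\eps=(\log1/\delta)^{-3/4}$, so that $s=1$. The control formula gives
\[
	u(x,1)=\eps\sup\big\{W^\delta[\gamma]\;:\;|\dot\gamma|\le1,\ \gamma_1=x\big\}.
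\]
By Theorem \ref{T:main}, this converges in probability, uniformly in $x$, to $\bar H(0,1)=(4\kappa/3)^{3/4}$.
\end{proof}

\appendix

\section{The noise below the regularization scale}\label{S:UV}

\begin{lemma}\label{L:UV}
With high probability, the stationary solution of \eqref{E:UV} satisfies $|Y^*_x|+\lambda^{-1}|Y^*|\le\eps^{1/4}$ on $\TT\times[0,T]$.
\end{lemma}

\begin{proof}
For $l\in2\pi\ZZ\setminus\{0\}$, set $\mu_l:=\hat\rho(\delta l)-\hat\theta(2^{-n}l)$. The $l$-th Fourier coefficient of $Y^*$ is an Ornstein-Uhlenbeck process with rate $r_l:=\nu l^2+\lambda^{-1}\le\lambda^{-1}\br{\lambda l}^2$ and variance $\eps^2|\mu_l|^2/(2l^2r_l)$. We have
\[
	\frac{|\mu_l|^2}{\lambda r_l}\le C\min\big((\lambda l)^2,(\lambda l)^{-2}\big).
\]
The first bound follows from $|\mu_l|\le C\lambda|l|$. The second follows from $\lambda r_l\ge(\lambda l)^2$ when $\lambda=\nu$, and from $|\mu_l|\le C/(\lambda|l|)$ when $\lambda=\delta$.

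Let $X$ be either $Y^*_x$ or $\lambda^{-1}Y^*$. Its $l$-th coefficient then has variance at most $C\eps^2\lambda\br{\lambda l}^{-2}$. Summing over $l$ gives $\EE|X(x,t)|^2\le C\eps^2$ and
\[
	\EE|X(x,t)-X(y,t')|^2\le C\eps^2\Big(\frac{|x-y|}\lambda+\Big(\frac{|t-t'|}\lambda\Big)^{1/2}\Big).
\]
By Dudley's bound and Gaussian concentration, the supremum of $|X|$ over a square of side $\lambda$ exceeds $\eps^{1/4}/2$ with probability at most $C\exp(-\eps^{-3/2}/C)$. The set $\TT\times[0,T]$ is covered by $C\lambda^{-2}\le C\exp(C\eps^{-4/3})$ such squares.
\end{proof}

\end{document}
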